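\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsfonts}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\<{\langle}
\def\>{\rangle}
\def\Var{\mathrm{Var}}
\def\Ent{\mathrm{Ent}}
\def\Ad{\mathrm{Ad}}
\def\E{\mathcal E}
\def\g{\mathfrak g}

\begin{document}

\title[Inequalities for Yang--Mills measures]{A logarithmic Sobolev inequality for two-dimensional Yang--Mills measures, uniform in the coupling and in the volume.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider lattice Yang--Mills theory in dimension two, with the heat kernel action and a compact, connected, simply connected structure group. We prove a logarithmic Sobolev inequality whose constant depends neither on the volume nor on the coupling, hence not on the lattice spacing. In particular the Langevin dynamics keeps a spectral gap all the way to the continuum limit. The result covers the plane, as well as tori and rectangles with arbitrary boundary conditions whose physical sides are bounded from below. For rectangles it fails for every group that is not simply connected.
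\end{abstract}

\maketitle

\textit{Key words:} logarithmic Sobolev inequality, Poincar\'e inequality, perturbation, Yang--Mills measure, Langevin dynamics, Brownian bridge.
\smallskip

\textit{MSC 2020:} 39B62, 60J60, 81T13, 81T25.

\section{Introduction.}

Let $G$ be a compact connected Lie group, equipped with a bi-invariant metric, and let $\g$ be its Lie algebra. We write $q_t$ for the density at time $t$, with respect to the normalized Haar measure, of the Brownian motion with generator $\frac12\Delta$ started at the identity $1$.

A configuration assigns an element $U_e\in G$ to each edge $e$ of $\mathbb Z^2$, reversed edges carrying inverse elements. The holonomy of a path is the product, from left to right, of the $U_e$ along it. For a plaquette (unit square) $p$, let $U_p$ be the counterclockwise holonomy based at its lower left corner. Given a lattice rectangle $\Lambda$ with sides $n$ and $m$, let $E(\Lambda)$ be the set of its edges that do not lie in $\partial\Lambda$. The Yang--Mills measure with coupling $t>0$ and boundary condition $\omega$ is
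\begin{equation}\label{eqym}
\mu_\Lambda^\omega(dU)=Z^{-1}\prod_{p\subset\Lambda}q_t(U_p)\prod_{e\in E(\Lambda)}dU_e\,,\qquad U=\omega\ \textrm{ on }\partial\Lambda .
\end{equation}
The same weight defines a measure on the discrete torus with sides $n,m\ge3$. It also defines a measure $\mu_{\mathbb Z^2}$, whose marginal on all the edges of a rectangle, boundary included, is $\prod_pq_t(U_p)\,dU$. This choice of weight, the heat kernel or Villain action, gives the exact law of the holonomies of the continuum Yang--Mills field on a grid of mesh $\sqrt t$ (see \cite{Dr89,GKS,Levy}). The physical sides of $\Lambda$ are thus $n\sqrt t$ and $m\sqrt t$.

For any of these measures $\mu$ put $\E(f)=\sum_e\mu(|\nabla_ef|^2)$, the sum running over the edges that are not frozen. We call $C_P(\mu)$ and $C_{LS}(\mu)$ the smallest constants for which
\begin{equation}\label{eqdef}
\Var_\mu(f)\le C_P(\mu)\,\E(f),\qquad \Ent_\mu(f^2)\le C_{LS}(\mu)\,\E(f)
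\end{equation}
hold for all smooth functions of finitely many edges. Recall that $2C_P\le C_{LS}$. These constants govern the relaxation of the Langevin dynamics associated with $\E$. In dimension two the product metric on the edge variables is exactly the discretized $\mathbb L^2$ metric on connections, so that this dynamics needs no time change as $t\to0$. Its continuum version on the torus was constructed by Chandra, Chevyrev, Hairer and Shen \cite{CCHS}. Chevyrev and Shen \cite{CS} proved that the lattice dynamics converge to it and that the Yang--Mills measure is invariant.
\medskip

The question we address is whether the constants in \eqref{eqdef} remain bounded when $t\to0$ and when the volume grows.

Here is what is known. Shen, Zhu and Zhu \cite{SZZ} obtained bounds independent of the volume, in every dimension, for the Wilson action at strong coupling, which corresponds to large $t$. They use the Bakry--Emery criterion, which is lost for small $t$. In dimension two and for fixed $t$, mixing arguments in the style of \cite{SZ,Cesi} reduce the problem to boxes of side $t^{-1/2}$. On such a box the Holley--Stroock theorem (see \cite{BGL}) only gives a constant $\exp(Ct^{-2})$. Bounds that survive the continuum limit have been found for scalar fields, by Bauerschmidt and Bodineau \cite{BB} for the sine-Gordon model and by Bauerschmidt and Dagallier \cite{BD} for $\varphi^4_2$ and $\varphi^4_3$. We know of no such bound for a non-abelian gauge theory, even for $C_P$ on the unit torus.

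We shall show in Theorem \ref{thmmain} that, if $G$ is simply connected,
\begin{equation}\label{eqmain}
\sup_{t>0}\ C_{LS}(\mu_{\mathbb Z^2})<+\infty .
\end{equation}
The same holds for all tori and all rectangles with physical sides at least $a>0$, uniformly in the boundary condition, with a constant depending only on $G$ and $a$.
\medskip

The method comes from the perturbation scheme of Cattiaux and Guillin \cite{CG}. To study $e^{-F}\mu$, one applies an inequality known for $\mu$ to $fe^{-F/2}$. This produces a potential term, which one tries to absorb, possibly after an integration by parts. For us the reference measure is a free Brownian motion on $G$, and the perturbation is the pinning imposed by the boundary holonomy. The resulting potential is the one found by Gross \cite{Gr91} on loop groups. It is not small, so that the smallness conditions of \cite{CG} are of no help. Our main point is that it can nevertheless be absorbed in the two-dimensional Dirichlet form, by integrating by parts in many small boxes whose size is adapted to $f$.
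\medskip

The paper is organized as follows. Section \ref{secbridge} deals with Brownian bridges on $G$. In Section \ref{secbox} we encode a rectangle by a bridge and treat rectangles of physical size of order one; Proposition \ref{propabsorb} is the heart of the proof. Section \ref{secvolume} passes to arbitrary volumes. The last section applies the result to the Langevin dynamics and shows that neither the assumption on the group nor the one on the action can simply be dropped.

Until subsection \ref{subsecsharp}, $G$ is simply connected. In particular $[\g,\g]=\g$.

\section{The Brownian bridge as a perturbed measure.}\label{secbridge}

\subsection{Notation and classical facts.}

Set $\kappa(\tau)=\max q_\tau/\min q_\tau$. This function is non-increasing, satisfies $\ln\kappa(\tau)\le C(1+1/\tau)$, and tends to $1$ exponentially fast as $\tau\to\infty$. In this section we fix $0<T_0<T_1$, and constants depend only on $G$, $T_0$ and $T_1$.

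Let $P$ be the law of the Brownian motion $(\gamma_s)_{s\le T}$ started at $1$, and let $\nu_z=\nu_z^T$ be the law of the bridge from $1$ to $z$. Under both, $\gamma$ is a semimartingale on $[0,T]$ (see \cite{Dr94}). Define
$$\beta_s=\int_0^s\circ\, d\gamma_r\,\gamma_r^{-1},$$
which is a $\g$-valued Brownian motion under $P$. For $h:[0,T]\to\g$ with $h_0=0$ and $\|h\|^2=\int|h'|^2<\infty$, let
$$D_h\Phi=\frac d{d\varepsilon}\Big|_{\varepsilon=0}\Phi(e^{\varepsilon h}\gamma).$$
We denote by $|D\Phi|$ the supremum of $D_h\Phi$ over $\|h\|\le1$. Under $\nu_z$ we impose in addition $h_T=0$. Right translations change neither $\beta$ nor $D$, so everything below applies to bridges with any starting point.

For a deterministic, continuous, piecewise smooth path $g$ with $g_0=1$, one has $d\beta(g\gamma)=\Ad_g(d\beta+g^{-1}g'ds)$. The Cameron--Martin theorem, disintegrated with respect to the endpoint, reads (see \cite{MM,Gr91})
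\begin{equation}\label{eqCM}
q_T(g_Tz)\,\nu_{g_Tz}(\Phi)=q_T(z)\,\nu_z\Big(\Phi(g\gamma)\,e^{-\int\<g^{-1}g',d\beta\>-\frac12\int|g^{-1}g'|^2}\Big).
\end{equation}
Taking $\Phi=1$ shows that the $\beta_s$ have exponential moments of all orders under $\nu_z$, uniformly in $s$. Put $w_h=\int\<h',d\beta\>$. For piecewise smooth $h,\tilde h$ vanishing at $0$ and $T$, differentiation gives
\begin{equation}\label{eqibp}
\nu_z(D_h\Phi)=\nu_z(\Phi\,w_h),\qquad D_{\tilde h}w_h=\int\<h',\tilde h'\>\,ds+\int\<[h',\tilde h],d\beta\>.
\end{equation}
Here $\Phi$ may be any smooth function of finitely many $\gamma_s$, $\beta_s$ and $w_h$, with polynomially bounded derivatives.

Our potential will be
$$W=1+|\beta_T|^2+\int_0^T|\beta_s|^2ds.$$
Since $D_h\beta_s=h_s+[h_s,\beta_s]-\int_0^s[h'_r,\beta_r]\,dr$, we have for $T\le T_1$
\begin{equation}\label{eqW}
|D\beta_T|\le C\sqrt W,\qquad |DW|\le CW .
\end{equation}
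Fix a smooth $\chi:\mathbb R^+\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\chi_R=\chi(W/R)$ for $R\ge1$. By \eqref{eqW}, $|D\chi_R|\le C\,\mathbf 1_{W\ge R}$.

We shall use two results from the literature.

\begin{theorem}\label{thmrappels}
\begin{enumerate}
\item[(1)] \emph{(Gross, see \cite{Gr91})} For $\Phi$ in the Malliavin--Sobolev space $\mathbb D^{1,2}$ of the Brownian motion $\int\gamma^{-1}\circ d\gamma$,
$$\Ent_P(\Phi^2)\le2\,P(|D\Phi|^2).$$
\item[(2)] \emph{(Aida \cite{Ai98,Ai04}, after Gross \cite{Gr93})} Let $G$ be simply connected and let $T$ be fixed. For each $r>0$ there is $\alpha(r)<\infty$ such that all smooth cylindrical $f$ satisfy
$$\Var_{\nu_1^T}(f)\le\alpha(r)\,\nu_1^T(|Df|^2)+r\|f\|_\infty^2 .$$
\end{enumerate}
\end{theorem}
Statement (1) is the Gaussian inequality, since $|D\Phi|$ is the norm of the Malliavin gradient.

\subsection{A log-Sobolev inequality with potential.}

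The next lemma is a version of the inequality of Gross \cite{Gr91} (see also \cite{Ai08}). We need it uniformly in $T$ and $z$, and we prove it with the substitution used in \cite{CG}.

\begin{lemma}\label{lemgross}
For $T\in[T_0,T_1]$, $z\in G$, $R\ge1$ and $f$ smooth and cylindrical,
$$\Ent_{\nu_z}(f^2\chi_R^2)\le C\,\nu_z(|Df|^2+Rf^2).$$
\end{lemma}

\begin{proof}
Let $O\subset\g$ be a small centered ball, on which $\exp$ is a diffeomorphism and the Haar measure reads $J(\xi)d\xi$. Put $g_\xi(s)=e^{s\xi/T}$. A path with $\gamma_T\in e^Oz$ is uniquely written $\gamma=g_\xi\gamma^0$ with $\xi\in O$ and $\gamma^0_T=z$. By \eqref{eqCM}, in these coordinates $P=e^{-F}d\xi\,\nu_z(d\gamma^0)$ with
$$F=\frac1T\<\xi,\beta_T(\gamma^0)\>+\frac{|\xi|^2}{2T}-\ln\big(q_T(z)J(\xi)\big).$$
Let $\Phi=f\chi_R$, normalized by $\nu_z(\Phi^2)=1$. Choose an even $\varphi\in C_c^\infty(O)$ with $\int\varphi^2=1$, and set
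$$\tilde\Phi(\gamma)=\Phi(\gamma^0)\,\varphi(\xi)\,e^{F/2},$$
extended by $0$. Note that $\beta_s(\gamma^0)=\int_0^s\Ad_{g_\xi^{-1}}d\beta-s\xi/T$ is, after an integration by parts, smooth in $\xi$ and affine in $\beta$. Hence $\tilde\Phi\in\mathbb D^{1,2}$ by the chain rule. We have $P(\tilde\Phi^2)=1$. Since $\varphi$ is even, the first term of $F$ does not contribute to the entropy, and
$$\Ent_P(\tilde\Phi^2)\ge\Ent_{\nu_z}(\Phi^2)-C .$$

When $\gamma$ moves in the direction $h$, the variable $\xi$ has a velocity $\dot\xi$ with $|\dot\xi|\le C|h_T|$. At the same time $\gamma^0$ moves in the direction $h^0=\Ad_{g_\xi^{-1}}h-g_\xi^{-1}\partial_\xi g_\xi\cdot\dot\xi$, which vanishes at both ends and satisfies $\|h^0\|\le C\|h\|$. With \eqref{eqW} this gives
$$|D\tilde\Phi|^2\le C\,e^{F}\,\mathbf 1_{O}(\xi)\,\big(|D\Phi|^2+W\Phi^2\big)(\gamma^0).$$
Theorem \ref{thmrappels} (1) now yields $\Ent_{\nu_z}(\Phi^2)\le C\nu_z(|D\Phi|^2+W\Phi^2)$. Finally $|D\Phi|\le|Df|+C|f|$ and $W\Phi^2\le2Rf^2$.
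\end{proof}

\subsection{What integration by parts controls.}

The form $\nu_z(|Df|^2)$ controls the square of the fluctuations of $\beta$ around its chord. Through a commutator it also controls the first power of $|\beta_T|$. It is important that $T$ may be arbitrarily small here.

\begin{lemma}\label{lemibp}
Let $0<T\le T_1$, $z\in G$, and let $f$ be smooth and cylindrical. Put $\lambda=\nu_z(f^2+|Df|^2)$. Then for all $s\le T$,
\begin{equation}\label{eqchord}
\nu_z\big(f^2\,|\beta_s-\tfrac sT\beta_T|^2\big)\le C\lambda ,
\end{equation}
and for every deterministic step function $A$ with values in the orthogonal group of $\g$,
\begin{equation}\label{eqlinear}
\nu_z\Big(f^2\,\Big|\int_0^TA_s\,d\beta_s\Big|\Big)\le C\lambda .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $Q=f^2\nu_z$ is a probability measure, so that $\lambda\ge1$. If $h$ takes its values in a line of $\g$, then $D_hw_h=\|h\|^2$, and \eqref{eqibp} gives
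$$Q(w_h^2)=2\nu_z(fw_hD_hf)+\|h\|^2\le\tfrac12Q(w_h^2)+2\lambda\|h\|^2 .$$
We absorb the first term and argue coordinate by coordinate. For every piecewise smooth scalar function $c$ with $\int_0^Tc=0$ we obtain
\begin{equation}\label{eqmeanzero}
Q\Big(\Big|\int c\,d\beta\Big|^2\Big)\le C\lambda\int c^2 .
\end{equation}
This contains \eqref{eqchord}.

Next let $u,v\in\g$ be unit vectors, and choose
$$h_s=\big(1-\cos\tfrac{2\pi s}T\big)u,\qquad \tilde h_s=\sin\tfrac{2\pi s}T\;v,\qquad \theta=\frac{\<[u,v],\beta_T\>}{\sqrt{1+|\beta_T|^2}}\,.$$
Then $\|h\|^2=\|\tilde h\|^2=2\pi^2/T$ and, by \eqref{eqibp},
\begin{equation}\label{eqcomm}
D_{\tilde h}w_h=\frac\pi T\Big\<[u,v]\,,\,\beta_T-\int\cos\tfrac{4\pi s}T\,d\beta_s\Big\>.
\end{equation}
The function $\theta$ is bounded and Lipschitz in $\beta_T$, and $D_{\tilde h}\beta_T=[v,\int\sin\frac{2\pi s}T\,d\beta_s]$. So \eqref{eqmeanzero} gives $Q(|D_{\tilde h}\theta|^2)\le C\lambda T$, as well as $Q(w_h^2+w_{\tilde h}^2)\le C\lambda/T$. Integrating by parts and using the Cauchy--Schwarz inequality,
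$$Q(\theta\,D_{\tilde h}w_h)=Q(\theta\,w_hw_{\tilde h})-2\nu_z(f\theta\,w_h\,D_{\tilde h}f)-Q(w_h\,D_{\tilde h}\theta)\le C\lambda/T .$$
Insert \eqref{eqcomm} and bound the cosine term by \eqref{eqmeanzero}. This gives
$$Q\Big(\frac{\<[u,v],\beta_T\>^2}{\sqrt{1+|\beta_T|^2}}\Big)\le C\lambda .$$
We sum over $u,v$ in an orthonormal basis. As $[\g,\g]=\g$, it follows that $Q(|\beta_T|)\le C\lambda$.

Finally let $\bar A$ be the mean value of $A$. Then $\int A\,d\beta=\bar A\beta_T+\int(A-\bar A)\,d\beta$, and \eqref{eqmeanzero} applies to each entry of $A-\bar A$.
\end{proof}

\subsection{A uniform weak Poincar\'e inequality.}

We first record a two-block inequality of the type introduced in \cite{Cesi,DPP}. We write $\Ent_\mu(f\,|\,X)$ for the expected entropy of $f\ge0$ under $\mu(\cdot\,|\,X)$.

\begin{lemma}\label{lemtwo}
Assume that under $\mu$ the pair $(X,Y)$ has a density $\rho$ with respect to a product probability measure, and that $\sup\rho\le K\inf\rho$. Then
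$$\Ent_\mu(f)\le K\big(\Ent_\mu(f\,|\,X)+\Ent_\mu(f\,|\,Y)\big),$$
and the same holds for the variance.
\end{lemma}

\begin{proof}
Under $\mu'=\mu/\rho(X,Y)$ the variables $X$ and $Y$ are independent. Hence
$$\Ent_{\mu'}(\mu'(f|X))+\Ent_{\mu'}(\mu'(f|Y))\le\Ent_{\mu'}(f),$$
which is the claim for $\mu'$ with $K=1$. Now $\Ent_\mu(f\,|\,X)$ is the infimum of $\mu(f\ln(f/c)-f+c)$ over positive functions $c$ of $X$, and $\Ent_\mu(f)$ is the infimum over constants. The integrand is nonnegative, so one passes from $\mu'$ to $\mu$ at the cost of a factor $K$, as in the Holley--Stroock theorem. For the variance use $(f-c)^2$.
\end{proof}

\begin{lemma}\label{lemweak}
There is a function $\alpha$ such that, for all $T\in[T_0,T_1]$, $z\in G$, $r>0$ and all smooth cylindrical $f$,
$$\Var_{\nu_z^T}(f)\le\alpha(r)\,\nu_z^T(|Df|^2)+r\|f\|_\infty^2 .$$
\end{lemma}

\begin{proof}
Take first $T=T_0$. It suffices to show that, for $|f|\le1$, the variance tends to $0$ with $\delta=\nu_z(|Df|^2)$, uniformly in $f$ and $z$.

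Write $z=e^\xi$ with $|\xi|\le\mathrm{diam}\,G$, and $f^0(\gamma)=f(g_\xi\gamma)$. Then $|Df^0|(\gamma)\le C|Df|(g_\xi\gamma)$. By \eqref{eqCM}, $\nu_z$ is the image under $\gamma\mapsto g_\xi\gamma$ of a measure $\rho\,\nu_1$, where $\nu_1(\rho^2)\le C$ and $\rho\ge 1/C_R$ on $\{W\le2R\}$. Consequently
$$\Var_{\nu_z}(f)\le C\,\Var_{\nu_1}(f^0)^{1/2},\qquad \nu_1(\chi_R^2|Df^0|^2)\le C\,C_R\,\delta .$$
Let $\alpha_0$ be given by Theorem \ref{thmrappels} (2). Applied to $f^0\chi_R$, that theorem gives
\begin{equation}\label{eqweakcut}
\Var_{\nu_1}(f^0)\le C\alpha_0(r)\big(C_R\,\delta+\nu_1(W\ge R)\big)+2r+2\nu_1(W\ge R).
\end{equation}
We conclude by choosing $r$ small, then $R$ large, then $\delta$ small.

Since $\chi_R$ is not cylindrical, \eqref{eqweakcut} needs an approximation. Replace $\beta_s$ in the definition of $W$ by $\sum_{s_i\le s}L(Y_i)$. Here $(s_i)$ is a subdivision, $Y_i=\gamma_{s_i}\gamma_{s_{i-1}}^{-1}$, and $L:G\to\g$ is smooth, equivariant under conjugation, and equal to $\exp^{-1}$ near $1$. One has $D_hL(Y_i)=[h_{s_i},L(Y_i)]+O(|h_{s_i}-h_{s_{i-1}}|)$. A summation by parts shows that the bound $|DW|\le CW$ persists, uniformly in the subdivision. The sums converge to $\beta$ uniformly in probability, and \eqref{eqweakcut} follows in the limit.

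For $T>T_0$ put $T'=\max(T_0,T-T_0/2)$. The intervals $[0,T']$ and $[T-T',T]$ overlap on a length at least $T_0/2$. Lemma \ref{lemtwo} thus applies to the restrictions of $\gamma$ to $[T',T]$ and to $[0,T-T']$, with $K=\kappa(T_0/2)$. The conditional laws are bridges of duration $T'$. So the statement for $T'$ implies the one for $T$, after $\alpha(r)$ is replaced by $2K\alpha(r/2K)$. We reach $T_0$ in at most $2T_1/T_0$ steps.
\end{proof}

\section{Rectangles of physical size one.}\label{secbox}

Fix $a>0$ and put $N=\lceil a/\sqrt t\,\rceil$. From now on constants depend only on $G$ and $a$.

\subsection{A rectangle is a bridge.}

The link between planar Yang--Mills fields and Brownian motion on $G$ is classical \cite{Dr89,GKS}. We need a form of it that keeps track of gradients.

Let $\Lambda=[0,n]\times[0,m]$ be any rectangle. Let $x(j,k)$ be the variable on the edge from $(j-1,k)$ to $(j,k)$, and $y(j,k)$ the one on the edge from $(j,k-1)$ to $(j,k)$. The vertical edges of $E(\Lambda)$ in the bottom row, which carry the $y(j,1)$, form the \emph{spine} $S(\Lambda)$. The other vertical edges of $E(\Lambda)$ are called \emph{tree edges}.

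For $1\le j\le n$ and $0\le k\le m$, let $\Gamma_{jm-k}$ be the holonomy of the path
$$(0,0)\to(j-1,0)\to(j-1,k)\to(j,k)\to(j,m)\to(n,m)$$
made of straight segments. The notation is consistent, since $(j,0)$ and $(j+1,m)$ give the same path. The elements $\Gamma_0$ and $\Gamma_{nm}$ depend only on the boundary condition. Two consecutive paths differ by one plaquette $p=p(i)$, each plaquette occurs once, and
\begin{equation}\label{eqincr}
\Gamma_i\,\Gamma_{i-1}^{-1}=V_p\,U_p\,V_p^{-1}.
\end{equation}
Here $V_p=V_p^\Lambda$ is the holonomy from $(0,0)$ along the bottom side and then straight up to the lower left corner of $p$.

Freeze the boundary and the tree edges. For $0<j<n$, the variable $y(j,1)$ is then a two-sided translate of $\Gamma_{jm}$. For $0<k<m$, the variable $x(j,k)$ is a two-sided translate of $\Gamma_{(j-1)m}^{-1}\Gamma_{jm-k}$, because the common initial segment of the two paths cancels. The map from these $nm-1$ variables to $(\Gamma_i)_{0<i<nm}$ is therefore a triangular diffeomorphism, and it preserves the Haar measure. By \eqref{eqincr}, under $\mu_\Lambda^\omega$ the sequence $(\Gamma_i)$ is a Brownian bridge of duration $T=nmt$, observed at the times $it$.

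We fill in this bridge by enlarging the probability space. Given $U$, let $\sigma_p$ be independent bridges of duration $t$ from $1$ to $U_p$, and let $\eta_p=\int_0^t\circ\,d\sigma_p\,\sigma_p^{-1}$. Then
$$\gamma^\Lambda_{(i-1)t+s}=V_p\,\sigma_p(s)\,V_p^{-1}\,\Gamma_{i-1},\qquad 0\le s\le t,\quad p=p(i),$$
is a Brownian bridge from $\Gamma_0$ to $\Gamma_{nm}$. The associated process $\beta^\Lambda$ satisfies
\begin{equation}\label{eqflux}
\beta^\Lambda_{it}-\beta^\Lambda_{(i-1)t}=\Ad_{V_p^\Lambda}\,\eta_p .
\end{equation}

A gauge transformation of $\Lambda$ acts by $U_{vv'}\mapsto g_vU_{vv'}g_{v'}^{-1}$, with $g_v=1$ for $v\in\partial\Lambda$. It preserves $\mu_\Lambda^\omega$ and the $\Gamma_i$, and it can be chosen to send all tree edges to $1$. A gauge invariant function is thus a function of the $\Gamma_i$, that is, a cylindrical function of $\gamma^\Lambda$. We write $D^\Lambda$ for the corresponding derivative.

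\begin{lemma}\label{lemgrad}
If $f$ is smooth and gauge invariant, then
$$|D^\Lambda f|^2\le2t\,m^2\sum_{e\in E(\Lambda)}|\nabla_ef|^2+2t\,n^2m\sum_{e\in S(\Lambda)}|\nabla_ef|^2 .$$
\end{lemma}

\begin{proof}
Keep the tree edges fixed and move $\Gamma_i$ to $e^{\varepsilon h_{it}}\Gamma_i$, where $\|h\|\le1$. The variable $y(j,1)$ has speed $|h_{jmt}|\le\sqrt T$, so the squared speeds on the spine sum to at most $n^2mt$. The variable $x(j,k)$ has squared speed
$$|h_{(jm-k)t}-h_{(j-1)mt}|^2\le mt\int_{(j-1)mt}^{jmt}|h'|^2,$$
and these sum to at most $m^2t$. The Cauchy--Schwarz inequality concludes.
\end{proof}

\subsection{Absorbing the potential.}\label{subsecabsorb}

In this subsection $N\ge2$, so that $a^2\le tN^2\le4a^2$, and both sides of $\Lambda$ lie in $[N/2,12N]$. Section \ref{secbridge} then applies with $T_0=a^2/4$ and $T_1=576a^2$. We write $\mu=\mu_\Lambda^\omega$, also for the enlarged measure, and we give the spine an extra weight, to be removed later:
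$$\E^*(f)=\E(f)+N\sum_{e\in S(\Lambda)}\mu(|\nabla_ef|^2).$$
By Lemma \ref{lemgrad}, gauge invariant functions satisfy
\begin{equation}\label{eqcompare}
\mu(|D^\Lambda f|^2)\le C\,\E^*(f).
\end{equation}

Let $W$ be the potential associated with $\gamma^\Lambda$. Lemma \ref{lemibp} bounds $\sqrt W$ by the energy, while Lemma \ref{lemgross} requires a bound by the square root of the energy. The second dimension supplies this gain.

\begin{proposition}\label{propabsorb}
If $f$ is smooth and gauge invariant, $\mu(f^2)=1$ and $\lambda=1+\E^*(f)$, then
$$\mu\big(f^2\sqrt W\big)\le C\sqrt\lambda .$$
\end{proposition}

\begin{proof}
In view of \eqref{eqchord} and \eqref{eqcompare}, we only have to show that $\mu(f^2|\beta_T^\Lambda|)\le C\sqrt\lambda$.

Let $1\le\ell\le N$ and $0\le r<\ell$ be integers. Cut $\Lambda$ along the vertical lines whose abscissa is a multiple of $\ell$, and along the horizontal lines whose height is $r$ modulo $\ell$. We get a family $\mathcal B_r$ of at most $CN^2/\ell^2$ rectangles, with sides at most $\ell$.

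Take $B\in\mathcal B_r$ and condition on the edges outside $E(B)$. The edges of $E(B)$ then follow the law \eqref{eqym} in $B$, and $f$ is invariant under the gauge transformations of $B$. With the same $\sigma_p$ we obtain a bridge $\gamma^B$, of duration at most $T_1$. For $p\subset B$, the paths defining $V_p^\Lambda$ and $V_p^B$ end with the same vertical segment, from the bottom side of $B$ to $p$. Before this segment neither of them uses an edge of $E(B)$. So $V_p^\Lambda(V_p^B)^{-1}$ is fixed by the conditioning. By \eqref{eqflux},
$$\beta_T^\Lambda=\sum_{B\in\mathcal B_r}\int A^B_s\,d\beta^B_s ,$$
where each $A^B$ is a step function of orthogonal maps that depends only on edges outside $E(B)$.

We apply \eqref{eqlinear} conditionally to each term, and then Lemma \ref{lemgrad} in $B$:
$$\mu(f^2|\beta_T^\Lambda|)\le C\frac{N^2}{\ell^2}+Ct\ell^2\,\E(f)+Ct\ell^3\sum_{B\in\mathcal B_r}\sum_{e\in S(B)}\mu(|\nabla_ef|^2).$$
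An edge outside $S(\Lambda)$ belongs to a spine $S(B)$ for at most one value of $r$. Averaging over $r$ and using $\ell\le N$, we find
\begin{equation}\label{eqscale}
\mu(f^2|\beta_T^\Lambda|)\le C\Big(\frac{N^2}{\ell^2}+\frac{\ell^2}{N^2}\,\E^*(f)\Big).
\end{equation}
For $\ell=1$ the sets $E(B)$ are empty, and the second term may be omitted.

Choose $\ell=\lceil N\lambda^{-1/4}\rceil$. Then $N^2/\ell^2\le\sqrt\lambda$. If $\ell\ge2$ we also have $\ell\le2N\lambda^{-1/4}$, so the second term in the parentheses is at most $4\sqrt\lambda$.
\end{proof}

\begin{remark}
The choice of $\ell$ has a physical reading, which plays no role in the proof. A constant field of strength $\sqrt\lambda$ puts a flux of order one in a box of side $\lambda^{-1/4}$. This is the scale of the unstable modes found by Nielsen and Olesen \cite{NO}. \hfill$\diamondsuit$
\end{remark}

A first moment bound on $\sqrt W$ is enough, thanks to the truncation method of \cite{BCLS}.

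\begin{proposition}\label{propweighted}
For every boundary condition and every smooth $f$, $\ \Ent_\mu(f^2)\le C\,\E^*(f)$.
\end{proposition}

\begin{proof}
In the first three steps all functions are gauge invariant. By mollification on $G^{nm-1}$, Lemmas \ref{lemgross} and \ref{lemweak} and Proposition \ref{propabsorb} extend to such functions when they are only Lipschitz.
\smallskip

\emph{Step 1: small supports cost energy.} Let $\mu(f^2)=1$ and $\lambda=1+\E^*(f)$. By Proposition \ref{propabsorb} and Markov's inequality, $\mu(f^2\chi_R^2)\ge1/2$ for $R=C\lambda$. By Jensen's inequality, Lemma \ref{lemgross} and \eqref{eqcompare},
$$\frac12\ln\frac1{\mu(f\ne0)}\le\Ent_\mu(f^2\chi_R^2)\le C\lambda .$$
In homogeneous form,
\begin{equation}\label{eqFK}
\mu(f^2)\,\ln\frac1{\mu(f\neq0)}\le C\big(\E^*(f)+\mu(f^2)\big).
\end{equation}

\emph{Step 2: a defective inequality.} Let again $\mu(f^2)=1$, and put $f_k=(|f|-2^k)_+\wedge2^k$ for $k\ge1$. Then $\mu(f_k\ne0)\le4^{-k}$ and $\mu(f_k^2)\ge4^k\mu(|f|\ge2^{k+1})$. Moreover $\sum_k\E^*(f_k)\le\E^*(f)$ and $\sum_kf_k^2\le f^2$. Applying \eqref{eqFK} to each $f_k$ gives
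\begin{equation}\label{eqdefective}
\begin{split}
\Ent_\mu(f^2)&\le\ln16+\sum_{k\ge1}4^{k+2}\ln(4^{k+2})\,\mu(|f|\ge2^{k+1})\\
&\le\ln16+C\sum_{k\ge1}k\,\mu(f_k^2)\le C\big(\E^*(f)+1\big).
\end{split}
\end{equation}

\emph{Step 3: tightening.} We follow the classical argument of \cite{Ai98,RW}. Let $f\ge0$ satisfy $\mu(f^2)=1$, $\mu(f\ne0)\le1/2$ and $\E^*(f)\le1$. By \eqref{eqdefective} there is a constant $M$ with $\mu(f^2\mathbf 1_{f>M})\le1/2$. Hence
$$\Var_\mu(f\wedge M)\ge\tfrac12\,\mu((f\wedge M)^2)\ge\tfrac14 .$$
Lemma \ref{lemweak} with $r=1/(8M^2)$, together with \eqref{eqcompare}, bounds $\E^*(f)$ from below by a positive constant. So $\mu(f^2)\le C\E^*(f)$ for all $f\ge0$ with $\mu(f\ne0)\le1/2$.

Apply this to the positive and negative parts of a function minus its median. We get $\Var_\mu(f)\le C\E^*(f)$. Rothaus' lemma (see \cite{BGL}),
$$\Ent_\mu(f^2)\le\Ent_\mu((f-\mu(f))^2)+2\Var_\mu(f),$$
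and \eqref{eqdefective} then prove the proposition for gauge invariant $f$.
\smallskip

\emph{Step 4: general functions.} Let $\bar f(U)=(\int f^2(g\cdot U)\,dg)^{1/2}$, where $dg$ is the Haar measure of the gauge group. By invariance of $\mu$,
$$\Ent_\mu(f^2)=\Ent_\mu(\bar f^2)+\int\Ent_{dg}\big(f^2(g\cdot U)\big)\,\mu(dU).$$
Gauge transformations act isometrically on each edge, so $\E^*(\bar f)\le\E^*(f)$. The measure $dg$ is a product of Haar measures of $G$, each vertex meets four edges, and each edge has two ends. By tensorization the last term is at most $8\,C_{LS}(\mathrm{Haar})\,\E(f)$.
\end{proof}

\subsection{Removing the weight.}

We recall Migdal's integration rule \cite{Mig}. Let $\mathcal P$ be a set of plaquettes, connected through common edges, and let $\tau=t\,|\mathcal P|$. Since $\int q_s(xg)q_{s'}(g^{-1}y)\,dg=q_{s+s'}(xy)$, we may merge the plaquettes one by one along a spanning tree of $\mathcal P$. Therefore
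\begin{equation}\label{eqmigdal}
\min q_\tau\le\int\prod_{p\in\mathcal P}q_t(U_p)\prod_edU_e\le\max q_\tau ,
\end{equation}
as soon as the integrated edges include those crossed by the spanning tree.

Now let a rectangle $\Lambda$ be the union of two rectangles $\Lambda'$ and $\Lambda''$, whose intersection is a band crossing $\Lambda$ and made of $\tau/t$ plaquettes. Let $X$ and $Y$ be the variables on $E(\Lambda)\setminus E(\Lambda')$ and on $E(\Lambda)\setminus E(\Lambda'')$. Their joint density is the product of a function of $X$, a function of $Y$, and the integral \eqref{eqmigdal} for the band. Lemma \ref{lemtwo} gives
\begin{equation}\label{eqsplit}
\Ent_{\mu_\Lambda^\omega}(f^2)\le\kappa(\tau)\int\Big(\Ent_{\mu_{\Lambda'}^U}(f^2)+\Ent_{\mu_{\Lambda''}^U}(f^2)\Big)\,\mu_\Lambda^\omega(dU).
\end{equation}

Let $C(n,m)$ be the supremum over $\omega$ of $C_{LS}(\mu_\Lambda^\omega)$, for $\Lambda$ with sides $n$ and $m$.

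\begin{proposition}\label{propbase}
For all $t>0$ and $n,m\in[N,12N]$, $\ C(n,m)\le C$.
\end{proposition}

\begin{proof}
If $N=1$, then $t\ge a^2$ and there are at most $144$ plaquettes. The Holley--Stroock theorem gives $C(n,m)\le\kappa(a^2)^{144}\,C_{LS}(\mathrm{Haar})$.

Let $N\ge2$. For each integer $0\le k\le m/4$, use \eqref{eqsplit} with $\Lambda'=[0,n]\times[k,m]$ and $\Lambda''=[0,n]\times[0,m-k]$. Here $\tau\ge a^2/2$. We apply Proposition \ref{propweighted} to $\Lambda'$, and its mirror image, with the spine in the top row, to $\Lambda''$. This gives
$$\Ent_{\mu_\Lambda^\omega}(f^2)\le C\,\E(f)+CN\sum_{e\in S_k}\mu_\Lambda^\omega(|\nabla_ef|^2),$$
where $S_k$ consists of the interior vertical edges of the rows $k+1$ and $m-k$. The sets $S_k$ are disjoint, and there are at least $N/4$ of them. It remains to average over $k$.
\end{proof}

\section{From one scale to all volumes.}\label{secvolume}

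We can now prove the result announced in the introduction. The bisection argument is the usual one for spin systems (see \cite{Cesi}).

\begin{theorem}\label{thmmain}
Let $G$ be compact, connected and simply connected. For each $a>0$ there is a constant $C(G,a)$ such that, for all $t>0$,
$$C_{LS}(\mu)\le C(G,a)$$
in each of the following cases:
\begin{enumerate}
\item[(1)] $\mu=\mu_\Lambda^\omega$, where both sides of $\Lambda$ are at least $a/\sqrt t$ and $\omega$ is arbitrary;
\item[(2)] $\mu$ is the measure on a torus whose sides are at least $a/\sqrt t$;
\item[(3)] $\mu=\mu_{\mathbb Z^2}$, or $\mu$ is its marginal on a rectangle of any size (free boundary condition).
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $n>12N$ and $m\ge N$. Put $s=\lfloor\sqrt{n/(4N)}\rfloor\ge1$ and $u_i=\lceil n/3\rceil+isN$ for $0\le i\le s$. All the $u_i$ lie in $[n/3,2n/3]$. For $1\le i\le s$ apply \eqref{eqsplit} to
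$$\Lambda'=[0,u_i]\times[0,m],\qquad \Lambda''=[u_{i-1},n]\times[0,m].$$
Here $\tau=sNmt\ge sa^2$. The edges counted twice are the interior edges of the overlap, and these sets are disjoint for distinct $i$. Averaging over $i$,
$$C(n,m)\le\Big(1+\frac1s\Big)\kappa(sa^2)\max_{n'}C(n',m)\le\Big(1+C\sqrt{N/n}\Big)\max_{n'}C(n',m),$$
where $n/3\le n'\le2n/3$.

We iterate until the width falls in $[N,12N]$. The widths decrease geometrically, so the product of the factors is bounded by a constant. We then do the same with the height, and conclude by Proposition \ref{propbase}.
\smallskip

(2) Let $X$ and $Y$ be the variables on the vertical circles with abscissae $0$ and $\lfloor n/2\rfloor$. These circles cut the torus into two parts, each of physical area at least $a^2/3$. By \eqref{eqmigdal}, Lemma \ref{lemtwo} applies with $K=\kappa(a^2/3)^2$. Conditionally on $X$, or on $Y$, it applies again with the same $K$ to the horizontal circles at heights $0$ and $\lfloor m/2\rfloor$. Given one vertical and one horizontal circle, the law is \eqref{eqym} on an $n\times m$ rectangle. Hence $C_{LS}(\mu)\le4K^2C(n,m)$.
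\smallskip

(3) Let $f$ depend on the edges of a rectangle $B$, and let $\Lambda$ contain $B$ in its interior. Apply \eqref{eqmigdal} to the plaquettes of $\Lambda$ outside $B$, and let $\tau$ be their physical area. The marginals of $\mu_\Lambda^\omega$ and $\mu_{\mathbb Z^2}$ on the edges of $B$ have a ratio between $\kappa(\tau)^{-1}$ and $\kappa(\tau)$. We let $\Lambda$ increase to $\mathbb Z^2$ in (1).
\end{proof}

\begin{remark}
The order of magnitude is optimal at every coupling. Indeed a single edge is Haar distributed under $\mu_{\mathbb Z^2}$, so that $C_{LS}(\mu_{\mathbb Z^2})\ge C_{LS}(\mathrm{Haar})$. On the other hand $C(G,a)$ is not explicit, because the function $\alpha$ of Theorem \ref{thmrappels} is not. \hfill$\diamondsuit$
\end{remark}

\section{Application to the Langevin dynamics.}

\subsection{Rates of convergence.}

Let $(U^s)_{s\ge0}$ be the diffusion with generator $\Delta-\nabla V\cdot\nabla$ on the edge variables, where $V=-\sum_p\ln q_t(U_p)$. We write $H$ for the relative entropy.

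\begin{corollary}\label{cordyn}
In cases (1) and (2) of Theorem \ref{thmmain}, with $C=C(G,a)$, the stationary process satisfies
$$|\mathrm{Cov}(f(U^0),g(U^s))|\le e^{-2s/C}\sqrt{\Var_\mu(f)\,\Var_\mu(g)}\,.$$
For any initial law, the law $\rho_s$ of $U^s$ satisfies $H(\rho_s|\mu)\le e^{-4s/C}H(\rho_0|\mu)$. If the edges are initially independent and Haar distributed, then
$$\|\rho_s-\mu\|_{TV}^2\le C'(G)\,nm\,(1+1/t)\,e^{-4s/C}.$$
\end{corollary}

\begin{proof}
The first two bounds are the semigroup forms of \eqref{eqdef} (see \cite{BGL}). The third follows from Pinsker's inequality and $H(\mathrm{Haar}|\mu)\le nm\ln\kappa(t)$.
\end{proof}

On the unit torus with mesh $\varepsilon$, that is $n=m=1/\varepsilon$ and $t=\varepsilon^2$, the relaxation time is thus bounded. Equilibrium is reached from a completely disordered state in a time $O(\ln(1/\varepsilon))$.

\begin{remark}
The covariance bound does not involve the mesh. It is therefore inherited by any limit in law of bounded observables of the stationary dynamics. We do not carry out here the identification of such limits with the process of \cite{CCHS}; convergence of the lattice dynamics is the subject of \cite{CS}. \hfill$\diamondsuit$
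\end{remark}

\subsection{The role of the assumptions.}\label{subsecsharp}

Theorem \ref{thmmain} characterizes simple connectedness. The obstruction is the topological freezing familiar from simulations.

\begin{proposition}
Let $G$ be compact and connected, but not simply connected. Take $\Lambda=[0,N]^2$, $t=N^{-2}$ and $\omega\equiv1$. There is $c>0$ such that $C_P(\mu_\Lambda^\omega)\ge e^{cN^2}$ for $N$ large enough.
\end{proposition}

\begin{proof}
Let $\zeta:G\to[0,1]$ be a smooth central function, supported in a small ball around $1$ and equal to $1$ on a smaller open ball $O$. Put $f=\prod_p\zeta(U_p)$ if the geodesic polygon through the $\Gamma_i$ is contractible, and $f=0$ otherwise. The homotopy class of the polygon is locally constant near the support of the product, so $f$ is smooth.

The $\Gamma_i$ sample a Brownian loop of duration $1$. Hence $f$ converges in law to the indicator that this loop is contractible. Each homotopy class has positive probability, so $\Var(f)$ stays bounded from below. On the other hand $|\nabla f|^2\le CN^2$, and $\nabla f=0$ unless some $U_p\notin O$. Each increment \eqref{eqincr} has a density at most $Cq_t$, so this event has probability at most $Ce^{-c'N^2}$.
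\end{proof}

\begin{remark}
The action matters too. Replace $q_t(U_p)$ by the Wilson weight $\exp(t^{-1}\mathrm{Re\,Tr}\,U_p)$ on $G=SU(d)$, with $d\ge5$. Since $\cos(2\pi/d)>0$, the central element $e^{2i\pi/d}\,Id$ is a strict local maximum of this weight, and it is not the global one. With free boundary conditions the law of a single $U_p$ is proportional to the weight. A cut-off function of $U_p$ around this local maximum then gives $C_P\ge e^{c/t}$ for small $t$. So the analogue of \eqref{eqmain} is false for the Wilson action in general. Our proof does not decide whether it holds for $SU(2)$ and $SU(3)$. \hfill$\diamondsuit$
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ai98} S. Aida. Uniform positivity improving property, Sobolev inequalities, and spectral gaps. \emph{J. Funct. Anal.} 158 (1998), 152--185.

\bibitem{Ai04} S. Aida. Weak Poincar\'e inequalities on domains defined by Brownian rough paths. \emph{Ann. Probab.} 32 (2004), 3116--3137.

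\bibitem{Ai08} S. Aida. Log-Sobolev inequalities with potential functions on pinned path groups. \emph{Commun. Stoch. Anal.} 2 (2008), no. 1.

\bibitem{BCLS} D. Bakry, T. Coulhon, M. Ledoux and L. Saloff-Coste. Sobolev inequalities in disguise. \emph{Indiana Univ. Math. J.} 44 (1995).

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and geometry of Markov diffusion operators.} Springer, 2014.

\bibitem{BB} R. Bauerschmidt and T. Bodineau. Log-Sobolev inequality for the continuum sine-Gordon model. \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{BD} R. Bauerschmidt and B. Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. \emph{Comm. Pure Appl. Math.} 77 (2024).

\bibitem{CG} P. Cattiaux and A. Guillin. Functional inequalities for perturbed measures with applications to log-concave measures and to some Bayesian problems. \emph{Bernoulli} 28 (2022).

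\bibitem{Cesi} F. Cesi. Quasi-factorization of the entropy and logarithmic Sobolev inequalities for Gibbs random fields. \emph{Probab. Theory Related Fields} 120 (2001).

\bibitem{CCHS} A. Chandra, I. Chevyrev, M. Hairer and H. Shen. Langevin dynamic for the 2D Yang--Mills measure. \emph{Publ. Math. IH\'ES} 136 (2022).

\bibitem{CS} I. Chevyrev and H. Shen. Invariant measure and universality of the 2D Yang--Mills Langevin dynamic. arXiv:2302.12160.

\bibitem{DPP} P. Dai Pra, A. M. Paganoni and G. Posta. Entropy inequalities for unbounded spin systems. \emph{Ann. Probab.} 30 (2002).

\bibitem{Dr89} B. K. Driver. YM$_2$: continuum expectations, lattice convergence, and lassos. \emph{Comm. Math. Phys.} 123 (1989).

\bibitem{Dr94} B. K. Driver. A Cameron--Martin type quasi-invariance theorem for pinned Brownian motion on a compact Riemannian manifold. \emph{Trans. Amer. Math. Soc.} 342 (1994).

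\bibitem{Gr91} L. Gross. Logarithmic Sobolev inequalities on loop groups. \emph{J. Funct. Anal.} 102 (1991).

\bibitem{Gr93} L. Gross. Uniqueness of ground states for Schr\"odinger operators over loop groups. \emph{J. Funct. Anal.} 112 (1993).

\bibitem{GKS} L. Gross, C. King and A. Sengupta. Two dimensional Yang--Mills theory via stochastic differential equations. \emph{Ann. Physics} 194 (1989).

\bibitem{Levy} T. L\'evy. Yang--Mills measure on compact surfaces. \emph{Mem. Amer. Math. Soc.} 166 (2003).

\bibitem{MM} M.-P. Malliavin and P. Malliavin. Integration on loop groups I. Quasi invariant measures. \emph{J. Funct. Anal.} 93 (1990).

\bibitem{Mig} A. A. Migdal. Recursion equations in gauge field theories. \emph{Sov. Phys. JETP} 42 (1975).

\bibitem{NO} N. K. Nielsen and P. Olesen. An unstable Yang--Mills field mode. \emph{Nuclear Phys. B} 144 (1978).

\bibitem{RW} M. R\"ockner and F.-Y. Wang. Weak Poincar\'e inequalities and $L^2$-convergence rates of Markov semigroups. \emph{J. Funct. Anal.} 185 (2001).

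\bibitem{SZZ} H. Shen, R. Zhu and X. Zhu. A stochastic analysis approach to lattice Yang--Mills at strong coupling. \emph{Comm. Math. Phys.} 400 (2023).

\bibitem{SZ} D. W. Stroock and B. Zegarlinski. The logarithmic Sobolev inequality for continuous spin systems on a lattice. \emph{J. Funct. Anal.} 104 (1992).

\end{thebibliography}
\end{document}
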